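\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,hyperref}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Mat{\operatorname{Mat}}

\begin{document}

\title{Irrationality of Floquet exponents of the Mathieu equation and its higher order analogs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Floquet exponent of the Mathieu equation $y''+(a-2q\cos 2w)y=0$ is irrational for all rational $a$ and $q\ne0$, so that such an equation has no nonzero periodic solution of any period. The same holds, with one explicit exception, for the operators $P(x\partial_x)-x-x^{-1}$, $P\in\Q[z]$, of arbitrary order. We also give a measure of irrationality, and show that Mathieu characteristic values at rational $q\ne0$ are not quadratic irrationals.

\medskip
MSC: 11J72, 34B30, 33E10, 39A06

\medskip
Keywords: Mathieu equation, monodromy, Hill determinant, $p$-curvature, Hankel determinant
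\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Description of the problem}

Take a polynomial $P\in\C[z]$ of degree $k\geqslant1$. The differential operator
\begin{equation}\label{L}
L_P=P(x\partial_x)-x-x^{-1}
\end{equation}
has irregular singularities at $0$ and $\infty$, and no others. We call $\nu\in\C$ an {\it exponent} of $P$ if $L_P$ annihilates a nonzero function $x^\nu\varphi(x)$ with $\varphi$ holomorphic on $\C\setminus\{0\}$. Equivalently, $e^{2\pi i\nu}$ is an eigenvalue of the monodromy of $L_P$.

The basic example is the Mathieu equation
\begin{equation}\label{mat}
y''+(a-2q\cos2w)\,y=0,\qquad q\ne0.
\end{equation}
In the variable $x=e^{2iw}$ it reads $L_Py=0$ with $P(z)=(a-4z^2)/q$, and $\mu=2\nu$ is its classical Floquet (or characteristic) exponent. Operators (\ref{L}) of higher order appear in the theory of the periodic quantum Toda chain \cite{Gu}.

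Exponents can be computed as zeros of Hill's infinite determinant \cite{Hi}, but no closed formula for them is known when $k\geqslant2$. We ask the first arithmetic question about these numbers: can a polynomial with rational coefficients have a rational exponent?

This can happen because of a symmetry. If
\begin{equation}\label{odd}
P(\rho-z)=-P(\rho+z),
\end{equation}
then all elements of $\rho+\Z$ are exponents (Remark 4.1). We call them {\it trivial}. They exist only for odd $k$. We prove that

\medskip
{\it every rational exponent of a nonconstant polynomial $P\in\Q[z]$ is trivial.}
\medskip

For the Mathieu equation with rational $a,q$ we show that even $\mu^2$ is irrational. In particular, the monodromy has infinite order and there is no nonzero periodic solution, whatever the period. Whether the exponents are transcendental remains open.

\subsection{Earlier work and outline of the method}

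For hypergeometric equations, spectral quantities are often within reach of transcendence theory. For example, Siegel \cite{Sie} proved that nonzero zeros of Bessel functions of rational index are transcendental. His method, like the later theory of arithmetic Gevrey series \cite{An}, needs bounds on denominators which are not available for the Mathieu equation.

A broader context is the problem, raised by Simpson \cite{Sim}, of deciding when a connection and its monodromy can both be defined over $\overline\Q$; see also \cite{EV}. One expects this only for connections of geometric origin. Our question is an irregular analog of a special case of this problem, for the simplest equation with an accessory parameter.

The analytic dependence of $\mu$ on $a,q$ has been studied in detail, see \cite{MS}, \cite{DU}. On the arithmetic side we are aware of two facts. First, a compact transcendental analytic arc contains $O(H^\varepsilon)$ rational points of height at most $H$ \cite{BP}, \cite{Pi}. This says nothing about a given point. Second, the values $\mu\in\Z$ are excluded by the classical argument behind Legendre's irrationality criterion for continued fractions \cite{Pe}. Indeed, in this case there is an even or odd periodic solution. After normalization, its Fourier coefficients are rational, have denominators of exponential growth, and decrease factorially, which is impossible.

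For $\mu\notin\Z$ this argument breaks down, because the Fourier coefficients cannot be normalized to be rational. We know of no rational pair $(a,q)$ with $q\ne0$ and real $\mu$ for which the irrationality of $\mu$ had been proved.

We work with finite sections of Hill's determinant in place of Fourier coefficients. They are rational whenever $P$ and $\nu$ are. A centered section of size $2n$ can be as large as $n!^{2k}$, but if $\nu$ is an exponent it grows at most exponentially. On the other hand, the sections satisfy a recurrence with polynomial coefficients. The $p$-curvature of this recurrence forces the Hankel determinants of the sequence of sections to be divisible by high powers of many primes $p$. These determinants must therefore vanish, and the sections satisfy a recurrence with constant coefficients. A comparison of degrees shows that this happens only in the case (\ref{odd}).

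The overall scheme, in which an assumed arithmetic relation makes a divergent series convergent and then rational, is due to B\'ezivin and Robba \cite{BR}; see also \cite{BBR}. Our Corollary 2.1 is a rationality criterion of the same kind as theirs. Divisibility of Hankel determinants was used in irrationality proofs for $q$-series by B\'ezivin \cite{Be}, and sequences that are recurrent modulo primes were studied by Perelli and Zannier \cite{PZ}. For the $p$-curvature of difference equations see \cite[Chapter 5]{PS} and \cite{BCS}. Our proofs do not rely on results of these works. The only nontrivial external input is the pair of classical estimates
\begin{equation}\label{primes}
\sum_{p\leqslant N}\frac{\log p}{p}=\log N+O(1),\qquad \sum_{p\leqslant N}\log p=O(N).
\end{equation}

\subsection{Plan of the paper}

Section 2 contains the divisibility theorem for Hankel determinants and the resulting rationality criterion.

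Section 3 describes the solutions of a pair of three-term recurrences which satisfy a recurrence with constant coefficients along the diagonal, and applies this to finite Hill determinants.

Section 4 proves the main result, Theorem 4.1. The Mathieu equation is treated in Corollary 4.2.

Section 5 deals with $\mu\in\Z$, where the method also covers real quadratic fields.

Section 6 gives a measure of irrationality.

\subsection{Notations}

We regard $\overline\Q$ as a subfield of $\C$. The norm $\|\cdot\|$ of a vector, matrix or polynomial is the largest absolute value of its entries or coefficients. The letter $C$ denotes positive constants independent of $n$, which may change from line to line.

The shift of sequences is $(Sh)_n=h_{n+1}$. A sequence of numbers, vectors or matrices is called {\it linear recurrent} if $(Q(S)h)_n=0$ for all large $n$, where $Q\in\C[T]$ is a nonzero polynomial.

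\section{Hankel determinants and the \texorpdfstring{$p$}{p}-curvature of a recurrence}

Let $B\in\Mat_r(\Z[z])$ and $Y_0\in\Z^r$. Define
\begin{equation}\label{rec}
Y_{n+1}=B(n)Y_n,\qquad n\geqslant0.
\end{equation}
Let $h_n$ be a fixed coordinate of $Y_n$, and put
$$H_N=\det(h_{i+j})_{0\leqslant i,j<N},\qquad H_0=1.$$

{\bf Theorem 2.1.} For every prime $p$ and every $N\geqslant1$,
\begin{equation}\label{ord}
\operatorname{ord}_pH_N\geqslant\sum_{i=0}^{N-1}\Big\lfloor\frac{i}{rp}\Big\rfloor.
\end{equation}
Consequently, there is an absolute constant $\kappa>0$ such that
\begin{equation}\label{low}
H_N=0\qquad\text{or}\qquad |H_N|\geqslant\big(\kappa N^{1/(2r)}\big)^{N^2}.
\end{equation}

{\bf Proof.} Put
$$\Psi(z)=B(z+p-1)\cdots B(z+1)B(z),$$
so that $Y_{n+p}=\Psi(n)Y_n$. The reduction of $\Psi$ modulo $p$ is the $p$-curvature of (\ref{rec}). Let $\chi\in\Z[T]$ be the monic characteristic polynomial of $\Psi(0)$.

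For an integer $n$, the factors of $\Psi(n)$ are, modulo $p$, a cyclic permutation of the factors of $\Psi(0)$. So the two matrices have the same characteristic polynomial modulo $p$, and the Cayley--Hamilton theorem gives
\begin{equation}\label{CH}
\chi(\Psi(n))\equiv0\pmod p.
\end{equation}
We need a version of this modulo powers of $p$.

\medskip
{\bf Lemma 2.1.} For each $l\geqslant0$, all terms of the sequence $\chi(S^p)^l\,Y$ are divisible by $p^{\lceil l/2\rceil}$.

{\bf Proof.} Let $I_l\subset\Z[t]$ be the additive span of the elements $p^\alpha t^\beta$ with $2\alpha+\beta\geqslant l$. It is an ideal, and both $pI_l$ and $tI_l$ lie in $I_{l+1}$. The binomial formula shows that
$$G(t+p)-G(t)\in I_{l+1}\qquad\text{for }G\in I_l.$$
Fix $n\geqslant0$ and define an additive operator $\phi$ on $\Mat_r(\Z[t])$ by
$$(\phi G)(t)=G(t+p)\,\Psi(n+t).$$
By the properties just listed, $\phi$ preserves each $\Mat_r(I_l)$ and acts on the quotient $\Mat_r(I_l)/\Mat_r(I_{l+1})$ as right multiplication by $\Psi(n)$. By (\ref{CH}), the operator $\chi(\phi)$ acts on this quotient by zero. Hence the matrix $G_l=\chi(\phi)^l(1)$ belongs to $\Mat_r(I_l)$, and $G_l(0)$ is divisible by $p^{\lceil l/2\rceil}$.

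The value of $\phi^m(1)$ at $t=0$ is $\Psi(n+(m-1)p)\cdots\Psi(n)$, and this matrix takes $Y_n$ to $Y_{n+mp}$. Therefore $(\chi(S^p)^lY)_n=G_l(0)Y_n$.

$\square$

\medskip
Put $l_i=\lfloor i/(rp)\rfloor$ and
$$Q_i(T)=T^{\,i-rpl_i}\chi(T^p)^{l_i}.$$
Since $Q_i$ is monic of degree $i$, unitriangular operations on rows and columns give
$$H_N=\det\Big(\big(Q_i(S)Q_j(S)h\big)_0\Big)_{0\leqslant i,j<N}.$$
By Lemma 2.1, the entry in position $(i,j)$ has $p$-adic order at least $(l_i+l_j)/2$. So each term in the expansion of the determinant has order at least $l_0+\dots+l_{N-1}$. This is (\ref{ord}).

If $H_N\ne0$, then (\ref{ord}) and (\ref{primes}) give
$$\log|H_N|\geqslant\sum_{p\leqslant N}\Big(\frac{N(N-1)}{2rp}-N\Big)\log p=\frac{N^2}{2r}\log N+O(N^2)$$
with an absolute implied constant. This is (\ref{low}).

$\square$

\medskip
The next lemma is Kronecker's argument, in the finite form needed in Section 6.

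\medskip
{\bf Lemma 2.2.} Let $1\leqslant N_0\leqslant N_1\leqslant\infty$ with $N_0$ finite, and assume that $H_N=0$ for all integers $N$ with $N_0\leqslant N\leqslant N_1$. Then there is a monic $Q\in\Q[T]$ of degree less than $N_0$ such that $(Q(S)h)_n=0$ for $0\leqslant n<N_1$.

{\bf Proof.} Let $e<N_0$ be the largest index with $H_e\ne0$. There is a monic $Q$ of degree $e$ such that the sequence $b=Q(S)h$ vanishes for $0\leqslant n<e$.

Suppose that $b_n=0$ for $n<M$, where $e\leqslant M<N_1$. In the matrix $(h_{i+j})_{0\leqslant i,j\leqslant M}$, column operations replace the entries with $j\geqslant e$ by $b_{i+j-e}$. These new entries vanish for $i+j<M+e$, and in particular for $i<e$. Thus
$$H_{M+1}=\pm H_e\,b_M^{\,M+1-e}.$$
Since $H_{M+1}=0$, we get $b_M=0$, and the lemma follows by induction.

$\square$

\medskip
{\bf Corollary 2.1.} Let $F$ be a number field, and let $Y_n$ satisfy (\ref{rec}) with $B\in\Mat_r(F[z])$ and $Y_0\in F^r$. If $\|\sigma Y_n\|\leqslant C^{n+1}$ for every embedding $\sigma:F\to\C$, then $Y_n$ is linear recurrent.

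{\bf Proof.} Write the entries of $Y_n$ in a basis of $F$ over $\Q$. The resulting coordinates satisfy a system (\ref{rec}) over $\Q$ of size $r[F:\Q]$. They are fixed linear combinations of the entries of the $\sigma Y_n$, so they also grow at most exponentially. Thus we may assume $F=\Q$.

Replacing $Y_n$ by $D^{n+1}Y_n$ for a suitable integer $D$, we may assume that $B$ and $Y_0$ are integral. For each coordinate we then have $|H_N|\leqslant N!\,C^{N^2}\leqslant(2C)^{N^2}$. By (\ref{low}), $H_N=0$ for all large $N$, and Lemma 2.2 applies with $N_1=\infty$.

$\square$

\section{Pairs of three-term recurrences and finite Hill determinants}

Let $f,g\in\C[z]$ be nonconstant. Consider functions $W:\Z^2\to\C$ such that
\begin{equation}\label{sys}
\begin{aligned}
W(m,n+1)+W(m,n-1)&=f(n)\,W(m,n),\\
W(m+1,n)+W(m-1,n)&=g(m)\,W(m,n).
\end{aligned}
\end{equation}
They form a four-dimensional space, the tensor product of the solution spaces of the two recurrences. Put
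$$X(m,n)=\begin{pmatrix}W(m,n)&W(m,n+1)\\W(m+1,n)&W(m+1,n+1)\end{pmatrix},\qquad
A_f(z)=\begin{pmatrix}0&1\\-1&f(z)\end{pmatrix}.$$
The system (\ref{sys}) says that
$$X(m+1,n)=A_g(m+1)X(m,n),\qquad X(m,n+1)=X(m,n)A_f(n+1)^{\mathsf T}.$$
So $\det X(m,n)$ does not depend on $m,n$, and any one matrix $X(m,n)$ can be chosen freely and determines $W$. The diagonal sequence $X_n=X(n,n)$ satisfies
\begin{equation}\label{diag}
X_{n+1}=A_g(n+1)\,X_n\,A_f(n+1)^{\mathsf T},
\end{equation}
which has the form (\ref{rec}) with $r=4$.

\medskip
{\bf Theorem 3.1.} Let $W$ be a nonzero solution of (\ref{sys}) for which $X_n$ is linear recurrent. Then there exist $j\in\Z$, $\lambda\in\{1,-1\}$ and $c\ne0$ such that $g(z)=\lambda f(z+j)$ and, for all $n\in\Z$,
\begin{equation}\label{shape}
W(n,n+j)=0,\qquad W(n,n+j+1)=c\lambda^n,\qquad W(n,n+j-1)=-c\lambda^n.
\end{equation}

{\bf Proof.} For large $n$ we have $X_n=\sum_\lambda\lambda^nR_\lambda(n)$, where $\lambda$ runs over a finite set of nonzero complex numbers and the $R_\lambda$ are nonzero polynomial matrices. This set is nonempty because $X_n\ne0$.

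The sequences $\lambda^n$ are linearly independent over $\C[n]$. Hence each term $\lambda^nR_\lambda(n)$ satisfies (\ref{diag}) identically in $n$. It is therefore the diagonal sequence of a nonzero solution $W_\lambda$ of (\ref{sys}), and $W=\sum_\lambda W_\lambda$.

Fix $\lambda$ and write $W_\lambda(n,n+j)=\lambda^nw_j(n)$. Then (\ref{sys}) becomes
\begin{align}
w_{j+1}(n)+w_{j-1}(n)&=f(n+j)\,w_j(n),\label{w1}\\
\lambda w_{j-1}(n+1)+\lambda^{-1}w_{j+1}(n-1)&=g(n)\,w_j(n).\label{w2}
\end{align}
The functions $w_0,w_1$ are polynomials, and by (\ref{w1}) so are all $w_j$. For the solution $W_\lambda$, the determinant of $X(n,n+j)$ equals $\lambda^{2n+1}$ times the polynomial
\begin{equation}\label{cas}
w_j(n)\,w_j(n+1)-w_{j+1}(n)\,w_{j-1}(n+1).
\end{equation}
This determinant does not depend on $n$, so the polynomial (\ref{cas}) is constant.

Suppose that no $w_j$ is zero, and choose $j$ for which $d=\deg w_j$ is minimal. By (\ref{w1}), one of $w_{j+1},w_{j-1}$ has degree at least $d+\deg f$, and the other has degree at least $d$. Then (\ref{cas}) has degree greater than $2d$, a contradiction. So $w_j=0$ for some $j$.

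Now (\ref{w1}) gives $w_{j-1}=-w_{j+1}$, and this polynomial is nonzero since $W_\lambda\ne0$. Equation (\ref{w2}) gives $\lambda^2w_{j+1}(n+1)=w_{j+1}(n-1)$. Comparing leading coefficients, we get $\lambda^2=1$. Then $w_{j+1}$ is periodic, hence equal to a constant $c\ne0$.

With $j+1$ in place of $j$, equations (\ref{w1}) and (\ref{w2}) read
$$w_{j+2}(n)=cf(n+j+1),\qquad \lambda^{-1}w_{j+2}(n-1)=c\,g(n).$$
Hence $g(z)=\lambda f(z+j)$. This identity determines $\lambda$ as the ratio of the leading coefficients of $g$ and $f$. So only one $\lambda$ occurs, $W=W_\lambda$, and (\ref{shape}) holds.

$\square$

\medskip
We now take $g(z)=f(-z)$. Let $u,v$ be solutions of
\begin{equation}\label{three}
c_{n+1}+c_{n-1}=f(n)\,c_n,\qquad n\in\Z,
\end{equation}
such that the constant $u_{n+1}v_n-u_nv_{n+1}$ equals $1$. Define
\begin{equation}\label{hill}
W_f(m,n)=u_nv_{-m}-u_{-m}v_n.
\end{equation}
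This function solves (\ref{sys}), and
\begin{equation}\label{init}
W_f(m,n)=0\ \text{ if } m+n=0,\qquad W_f(m,n)=1\ \text{ if } m+n=1.
\end{equation}
In particular, it does not depend on the choice of $u,v$. For $m+n\geqslant2$, it is the finite Hill determinant: the determinant of the tridiagonal matrix with $f(1-m),\dots,f(n-1)$ on the diagonal and $-1$ next to the diagonal.

Denote the diagonal sequence of $W_f$ by $X_n[f]$. It is given by (\ref{diag}) and
\begin{equation}\label{X0}
X_0[f]=\begin{pmatrix}0&1\\1&f(0)\end{pmatrix}.
\end{equation}
Its entries are polynomials with integer coefficients in the coefficients of $f$.

\medskip
{\bf Corollary 3.1.} If $f$ is nonconstant and $X_n[f]$ is linear recurrent, then $f(l-z)=-f(l+z)$ for some $l\in\Z$.

{\bf Proof.} Apply Theorem 3.1 and compare (\ref{shape}) with (\ref{init}). If $j$ were odd, then for $n=(1-j)/2$ the value $W_f(n,n+j)$ would be both $0$ and $1$. So $j=2l$.

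Taking $n=-l$ in the second formula of (\ref{shape}) and $n=1-l$ in the third, we get
$$c\lambda^{-l}=1,\qquad -c\lambda^{1-l}=1.$$
Hence $\lambda=-1$ and $f(-z)=-f(z+2l)$. It remains to replace $z$ by $z-l$.

$\square$

\section{Irrationality of the exponents}

{\bf Theorem 4.1.} Let $P\in\overline\Q[z]$ be nonconstant and let $\nu\in\overline\Q$. Assume that $\sigma\nu$ is an exponent of $\sigma P$ for every automorphism $\sigma$ of $\overline\Q$. Then $\nu$ is a trivial exponent, that is, (\ref{odd}) holds for some $\rho\in\nu+\Z$.

{\bf Proof.} Put $f(z)=P(\nu+z)$. Since $x^{-\nu}L_P\,x^\nu=L_f$, the assumption says that $0$ is an exponent of every $\sigma f$. We use the following estimate.

\medskip
{\bf Lemma 4.1.} Let $f\in\C[z]$ have degree $k\geqslant1$. If $0$ is an exponent of $f$, then $\|X_n[f]\|\leqslant C^{n+1}$ for $n\geqslant0$.

{\bf Proof.} By induction in both directions, every solution $v$ of (\ref{three}) satisfies
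\begin{equation}\label{big}
|v_n|\leqslant C^{|n|+1}\,|n|!^{\,k}.
\end{equation}
Let $u$ be a bounded solution and put $M_n=\sup_{|j|\geqslant n}|u_j|$. There is $\delta>0$ such that $|f(j)|\geqslant\delta n^k$ whenever $|j|\geqslant n$ and $n$ is large. For such $n$, equation (\ref{three}) gives $\delta n^kM_n\leqslant2M_{n-1}$. Hence every bounded solution satisfies
\begin{equation}\label{small}
|u_n|\leqslant C^{|n|+1}\,|n|!^{\,-k}.
\end{equation}

By assumption, $L_f$ annihilates a nonzero Laurent series $\sum u_nx^n$ convergent on $\C\setminus\{0\}$. Its coefficients form a bounded solution of (\ref{three}). Use this solution in (\ref{hill}), together with any $v$ normalized as required there. If $m,m'\in\{n,n+1\}$, then (\ref{big}) and (\ref{small}) give
$$|W_f(m,m')|\leqslant2\,C^{2n+4}(n+1)^k.$$
These four values are the entries of $X_n[f]$.

$\square$

\medskip
Let $F$ be the number field generated by the coefficients of $f$. Then $X_n[f]$ has entries in $F$ and satisfies (\ref{diag}). Every embedding $\sigma:F\to\C$ extends to an automorphism of $\overline\Q$, and $\sigma X_n[f]=X_n[\sigma f]$. By Lemma 4.1, all these sequences grow at most exponentially.

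By Corollary 2.1, $X_n[f]$ is linear recurrent. Corollary 3.1 now gives (\ref{odd}) with $\rho=\nu+l$.

$\square$

\medskip
In the next two statements, $K$ is $\Q$ or an imaginary quadratic field.

\medskip
{\bf Corollary 4.1.} Let $P\in K[z]$ be nonconstant. If all roots of a nonconstant polynomial $R\in K[z]$ are exponents of $P$, then they are trivial exponents. In particular, no nontrivial exponent of $P$ belongs to $K$.

{\bf Proof.} If $\nu$ is an exponent of $P$, then $\bar\nu$ is an exponent of $\bar P$, as one sees by conjugating the Laurent coefficients. Every automorphism of $\overline\Q$ either fixes $K$ pointwise or does so after composition with complex conjugation. So it suffices to check the assumption of Theorem 4.1 for automorphisms fixing $K$. These fix $P$ and permute the roots of $R$.

$\square$

\medskip
{\bf Corollary 4.2.} Let $a,q^2\in K$ and $q\ne0$. Let $\mu$ be any determination of the Floquet exponent of (\ref{mat}). Then $\mu^2\notin K$. Equation (\ref{mat}) has no nonzero periodic solution.

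{\bf Proof.} Let $P(z)=(a-4z^2)/q$ and $\nu=\mu/2$, and suppose that $\mu^2\in K$. An automorphism fixing $K$ sends $(P,\nu)$ to one of the four pairs $(\pm P,\pm\nu)$. In each of these pairs the number is an exponent of the polynomial. Indeed, the change of Laurent coefficients $c_n\mapsto(-1)^nc_n$ replaces $P$ by $-P$, and $c_n\mapsto c_{-n}$ replaces $\nu$ by $-\nu$ because $P$ is even.

The other automorphisms are handled by complex conjugation, as above. So Theorem 4.1 gives (\ref{odd}), which is impossible for a polynomial of degree $2$.

If a nonzero solution $y$ has period $\omega\ne0$, then so does $2q\cos2w=a+y''/y$. Hence $\omega\in\pi\Z$, and a nonzero power of the monodromy has eigenvalue $1$. Then some exponent is rational, which we have just excluded.

$\square$

\medskip
{\bf Example 4.1.} The damped equation $y''+by'+(a-2q\cos2w)y=0$ corresponds to $P(z)=(a+2ibz-4z^2)/q$. By Corollary 4.1 with $K=\Q(i)$, it has no nonzero periodic solution for rational $a,b$ and rational $q\ne0$.

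\medskip
{\bf Remark 4.1.} The exception in Theorem 4.1 does occur. Assume (\ref{odd}); after a shift we may take $\rho=0$. The substitution $x\mapsto-1/x$ takes $L_P$ to $-L_P$, so the monodromy is conjugate to its inverse. The coefficient of $z^{k-1}$ in $P$ vanishes, so the Wronskian is single-valued and the monodromy has determinant $1$. Thus the eigenvalues different from $\pm1$ come in pairs, and $-1$ has even multiplicity. Since $k$ is odd, $1$ is an eigenvalue.

\medskip
{\bf Remark 4.2.} The proof uses the assumption on all conjugates. At a conjugate for which it fails, the available bound is $\|X_n\|\leqslant C^{n+1}n!^{2k}$, and (\ref{low}) is too weak to compensate for it. This is why we obtain irrationality and not transcendence.

\section{The case of Mathieu characteristic values}

The characteristic values $a_n(q)$, $b_n(q)$ are the values of $a$ for which (\ref{mat}) has a nonzero solution with $y(w+2\pi)=y(w)$. In this case we can allow one conjugate to be uncontrolled.

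\medskip
{\bf Theorem 5.1.} Let $a$ and $q\ne0$ belong to a quadratic field $F$, real or imaginary. Then (\ref{mat}) has no nonzero solution with $y(w+2\pi)=y(w)$. In particular, for rational $q\ne0$ no characteristic value is algebraic of degree at most $2$.

{\bf Proof.} If $y$ is such a solution, then one of $y(w)\pm y(w+\pi)$ is nonzero. So $P(z)=(a-4z^2)/q$ has an exponent $\nu\in\{0,1/2\}$, and the recurrence (\ref{three}) with $f(z)=P(\nu+z)$ has a nonzero bounded solution $u$.

Since $f(-z-2\nu)=f(z)$, the sequence $u_{-n-2\nu}$ is also a bounded solution. Passing to the sum or the difference, we may assume that $u_{-n-2\nu}=\pm u_n$. For $\nu=0$ this gives $2u_1=f(0)u_0$ or $u_0=0$. For $\nu=1/2$ it gives $u_{-1}=\pm u_0$. In each case two consecutive terms are linearly dependent over $F$, so after rescaling all $u_n$ lie in $F$.

Let $\sigma$ be the nontrivial automorphism of $F$. The function
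$$W(m,n)=\sigma(u_m)\,u_n$$
is a nonzero solution of (\ref{sys}) with $g=\sigma f$. The sequence $u$ satisfies (\ref{small}) and the sequence $\sigma u$ satisfies (\ref{big}), both with $k=2$. Hence $X_n$ and $\sigma X_n$ grow at most exponentially. By Corollary 2.1, $X_n$ is linear recurrent.

Theorem 3.1 now gives an integer $j$ such that
$$\sigma(u_n)\,u_{n+j}=0,\qquad \sigma(u_n)\,u_{n+j+1}\ne0\qquad\text{for all }n\in\Z.$$
The second relation says that no $u_n$ vanishes, which contradicts the first.

$\square$

\section{A measure of irrationality}

The constant in (\ref{low}) does not depend on the recurrence. This allows us to make the proof of Theorem 4.1 quantitative.

\medskip
{\bf Theorem 6.1.} Let $f\in\C[z]$ have degree $k\geqslant1$, and let $0$ be a nontrivial exponent of $f$. There is a constant $C=C(f)$ such that
$$\|f-\tilde f\|\geqslant s^{-Cs^{16}}$$
for every integer $s\geqslant2$ and every $\tilde f\in s^{-1}\Z[z]$ of degree at most $k$.

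{\bf Proof.} All constants below depend only on $f$. Put $\varepsilon=\|f-\tilde f\|$.

If a polynomial of degree $k$ is odd about a point, that point is the mean of its roots. So among polynomials of degree $k$, those which are odd about an integer form a closed set. Choose $\varepsilon_0\in(0,1)$ such that $\varepsilon<\varepsilon_0$ implies that $\tilde f$ has degree $k$ and is not odd about any integer. We may assume $\varepsilon<\varepsilon_0$. By Corollary 3.1, the sequence $X_n[\tilde f]$ is then not linear recurrent.

On the ball of radius $1$ around $f$, in the space of polynomials of degree at most $k$, formula (\ref{diag}) bounds the entries of $X_n$ by $C^{n+1}n!^{2k}$. These entries are holomorphic on the ball. The Schwarz lemma and Lemma 4.1 therefore give
\begin{equation}\label{near}
\|X_n[\tilde f]\|\leqslant C^{n+1}\big(1+\varepsilon\,n!^{2k}\big).
\end{equation}

Regard $Y_n=s^{2n+1}X_n[\tilde f]$ as a vector with four coordinates. By (\ref{diag}) and (\ref{X0}), it satisfies (\ref{rec}) with $Y_0\in\Z^4$ and with $B\in\Mat_4(\Z[z])$ of degree at most $2k$. Choose a coordinate $h_n$ which is not linear recurrent.

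If $\varepsilon\,(2N)!^{2k}\leqslant1$, then (\ref{near}) gives $|H_N|\leqslant(C_1s^2)^{N^2}$. Choose a positive integer $C_2$ with $\kappa C_2^{1/8}>C_1$, and put
$$N_0=C_2s^{16},\qquad N_1=8k(N_0+3).$$
We claim that
\begin{equation}\label{claim}
\varepsilon>(2N_1)!^{-2k}.
\end{equation}
Since $\log(2N_1)!=O(s^{16}\log s)$, this implies the theorem.

Suppose that (\ref{claim}) fails. Then (\ref{low}) with $r=4$ shows that $H_N=0$ for $N_0\leqslant N\leqslant N_1$. By Lemma 2.2 there is a monic $Q$ of degree less than $N_0$ such that $b=Q(S)h$ vanishes for $0\leqslant n<N_1$. We show, by a simple zero estimate in the manner of Shidlovskii, that $b_n=0$ for all large $n$. This will contradict the choice of $h$.

We have $b_{n+i}=R_i(n)Y_n$ for row vectors $R_i\in\Q[z]^4$ such that
$$R_{i+1}(z)=R_i(z+1)B(z),\qquad \deg R_i\leqslant2k(N_0-1+i).$$
If $R_0=0$ there is nothing to prove. Otherwise let $d\leqslant4$ be the largest number such that $R_0,\dots,R_{d-1}$ are linearly independent over $\Q(z)$. Their span is stable under $R(z)\mapsto R(z+1)B(z)$, so it contains every $R_i$.

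Let $\Delta(z)$ be a nonzero $d\times d$ minor of the matrix with rows $R_0,\dots,R_{d-1}$. By Cramer's rule, each $\Delta R_i$ is a linear combination of these rows with polynomial coefficients. Since $\deg\Delta\leqslant8k(N_0+2)$, there is an integer $n_0$ with
$$0\leqslant n_0\leqslant8k(N_0+2),\qquad \Delta(n_0)\ne0.$$
Then each $b_{n_0+i}$, $i\geqslant0$, is a linear combination of $b_{n_0},\dots,b_{n_0+d-1}$. These numbers vanish because $n_0+3<N_1$. So $b_n=0$ for all $n\geqslant n_0$, and (\ref{claim}) is proved.

$\square$

\medskip
{\bf Corollary 6.1.} Let $P\in\Q[z]$ have degree $k\geqslant1$, and let $\nu$ be a nontrivial exponent of $P$. There is a constant $C$ such that
$$\Big|\nu-\frac ms\Big|\geqslant s^{-Cs^{16k}}$$
for all integers $m$ and $s\geqslant2$.

{\bf Proof.} We may assume $|\nu-m/s|\leqslant1$. Take $f(z)=P(\nu+z)$ and $\tilde f(z)=P(m/s+z)$. Then $\|f-\tilde f\|\leqslant C|\nu-m/s|$. If $D$ is a common denominator of the coefficients of $P$, then $Ds^k\tilde f\in\Z[z]$. Apply Theorem 6.1 with $Ds^k$ in place of $s$.

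$\square$

\end{document}
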